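\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Non-smoothable topological symplectic structures\\ in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper is about symplectic manifolds in the $C^0$ category, the simplest case for us being the ruled surface $T^2\times S^2$. A homeomorphism between symplectic manifolds is called symplectic if near each point it is a uniform limit of smooth symplectic embeddings. A {\it topological symplectic structure} is a maximal atlas whose transition maps are symplectic homeomorphisms. An isomorphism of such structures is a homeomorphism which is symplectic in the charts, and a structure is {\it smoothable} if it is isomorphic to a smooth symplectic manifold. We prove that there are structures which are not smoothable, in dimension four and in every higher even dimension.

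\begin{theorem}\label{main}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\ge 4$ with $b_1(M)>0$. Then $M$ carries infinitely many pairwise non-isomorphic topological symplectic structures, none of which is smoothable. They can all be chosen to have symplectic class $[\omega]$.
\end{theorem}

The symplectic class of a topological structure is defined in section 4. The theorem excludes isomorphisms with all smooth symplectic manifolds, whatever their diffeomorphism type. Four is the lowest possible dimension, since a structure on a surface amounts to an orientation and an area measure.

Symplectic topology is founded on the theorem of Y. Eliashberg and M. Gromov that a diffeomorphism which is a uniform limit of symplectomorphisms is symplectic, see V. I. Arnold's survey \cite{arnold}. A basic problem since then has been to find out whether the standard objects have exotic relatives. For smooth objects in ruled surfaces the answer is often no. Starting from Gromov's foliations by holomorphic spheres \cite{gr}, R. Hind showed in \cite{hind} that $S^2\times S^2$ contains no knotted Lagrangian sphere. Similarly, by \cite{lm} and \cite{ll}, a symplectic form on a ruled surface is determined up to diffeomorphism by its cohomology class. Theorem \ref{main} shows that this uniqueness fails for topological structures on every irrational ruled surface.

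The closest earlier work is that of D. Cristofaro-Gardiner and B. Zhang \cite{cz}. They prove that a topological symplectic $4$-manifold has a canonical bi-Lipschitz structure. They deduce that some $4$-manifolds have no topological symplectic structure, and that some homeomorphic smooth symplectic $4$-manifolds are not symplectically homeomorphic. To our knowledge no non-smoothable structure was previously known in dimension four.

Our examples come from the discontinuity of the Calabi invariant. We cut $M$ open along a thin wall containing an essential circle, and reglue by an infinite product of disjoint twists. The $i$th twist has Calabi invariant $i$, and is included or left out according to the $i$th digit of a sequence $\eps\in\{0,1\}^{\mathbb N}$. This gives structures $X_\eps$, all of class $[\omega]$. When $M=T^2\times S^2$, each $X_\eps$ is the product of a circle with the mapping torus of an area preserving homeomorphism of $S^2$. Theorem \ref{main} will follow from the next statement.

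\begin{theorem}\label{alt}
At least one of the following holds.

(a) For each $\eps_0$, the set of $\eps$ with $X_\eps\cong X_{\eps_0}$ is meagre in $\{0,1\}^{\mathbb N}$.

(b) $M$ carries topological symplectic structures of class $[\omega]$ and arbitrarily large volume.
\end{theorem}

The idea is as follows. A single twist can be removed by a shear, but the shear pushes a large volume around the circle. If (a) fails, a Baire category argument shows that a twist can also be removed by a $C^0$-small isomorphism. By using the two methods at different points of the circle we increase the volume while hardly changing the symplectic class. To see that the class behaves in this way we use the rigidity of Lagrangian tori. We do not determine which alternative holds, so the proof does not single out an example. It also leaves open the simply connected case, including $S^2\times S^2$, and the question of symplectic bi-Lipschitz refinements raised in \cite{cz}.

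Several ingredients are borrowed. Infinite twists go back to A. Fathi and are central in \cite{chs}. The interpretation of the Calabi invariant as a helicity is due to J.-M. Gambaudo and \'E. Ghys \cite{gg}. Its extensions to homeomorphisms are known to depend on the axiom of choice, see \cite{chmss} and \cite{es}, and our category argument exploits the same failure of measurability. Lagrangian spectral invariants were applied to local $C^0$ questions in \cite{hls}, and the exchange of factors in Lemma \ref{swap} is a device of L. Buhovsky, V. Humili\`ere and S. Seyfaddini \cite{bhs}.

Section 2 collects the results from Floer theory that we need. In section 3 we attach an action to symplectic embeddings close to the identity, and in section 4 we use it to construct the symplectic class. The structures $X_\eps$ are studied in section 5, and both theorems are proved in section 6.

\section{Exact Lagrangians in cotangent bundles of tori}

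Let $Q=T^m$ be a flat torus, $\lambda$ the Liouville form on $T^*Q$, and $D_r$ the open disk bundle of radius $r$. By a Lagrangian in $T^*Q$ we will mean a closed connected exact Lagrangian submanifold $L$, together with a primitive $f_L$ of $\lambda|_L$. Adding a constant $s$ to the primitive gives $L+s$. The zero-section with primitive $0$ is denoted by $O$.

We also write $\lambda$ for the standard primitive of the symplectic form on $\R^{2m}$. An {\it exact embedding} of an open subset of either space is a symplectic embedding $g$ together with a function $S_g$ such that $g^*\lambda-\lambda=dS_g$. These are composed and inverted using the rule $S_{gh}=S_g\circ h+S_h$. They act on Lagrangians by $f_{gL}\circ g=f_L+S_g$. Adding a constant $s$ to $S_g$ gives $g+s$.

Floer homology $HF(L,L')$ is taken with $\Z/2$ coefficients. It is filtered by the action $f_{L'}-f_L$ of the intersection points. Our conventions are that the differential lowers the action and that the product is subadditive. The following is due to M. Abouzaid \cite{ab} and T. Kragh \cite{kr}, extending \cite{fss}.

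\begin{theorem}\label{nearby}
Any two Lagrangians $L,L'\subset T^*Q$ are isomorphic in the Fukaya category. In particular $HF(L,L')\cong H_*(Q;\Z/2)$, and there is an element of $HF(L,L')$ the product with which is an isomorphism $HF(L',L'')\to HF(L,L'')$ for every $L''$.
\end{theorem}

Define
$$\ell(L,L')=\inf\{s \mid HF^{<s}(L,L')\to HF(L,L')\mbox{ is onto}\},$$
extended by continuity to pairs which are not transverse. This is the largest spectral invariant of the pair. By Poincar\'e duality $-\ell(L',L)$ is the smallest, so the spectral norm is
$$\gamma(L,L')=\ell(L,L')+\ell(L',L).$$
We need C. Viterbo's conjectured bound on this norm, which was proved for tori by E. Shelukhin \cite{sh}. The theorem there is stated for $r=1$ and arbitrary exact Lagrangians, and the general case follows by scaling the fibers.

\begin{theorem}\label{viterbo}
There is a constant $C$, depending only on $Q$, such that $\gamma(L,L')\le Cr$ for all Lagrangians $L,L'\subset D_r$.
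\end{theorem}

\begin{lemma}\label{ell}
(i) $\ell(L,L+s)=s$.

(ii) $0\le \ell(L_1,L_2)+\ell(L_2,L_3)-\ell(L_1,L_3)\le\min\{\gamma(L_1,L_2),\gamma(L_2,L_3)\}$.

(iii) If $L,L'\subset D_r$ and $g$ is an exact embedding of a neighborhood of $\overline{D_r}$ into $T^*Q$, then $\ell(gL,gL')=\ell(L,L')$.
\end{lemma}

{\bf Proof} For (i), perturb $L$ by a small Morse function. All generators then have action close to $s$.

By Theorem \ref{nearby}, every class in $HF(L_1,L_3)$ is a product of classes in $HF(L_1,L_2)$ and $HF(L_2,L_3)$. This gives the first inequality in (ii). The second follows by applying the first to the triples $(L_1,L_3,L_2)$ and $(L_2,L_1,L_3)$.

For (iii), note that $g$ identifies intersection points and their actions. After changing $\lambda$ by a compactly supported exact form, $g(\overline{D_r})$ is a Liouville subdomain. Choose an almost-complex structure of contact type along its boundary. By \cite[Lemma 7.2]{as} the Floer strips stay in the subdomain, so the two filtered complexes can be identified. \qed

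\section{The action of a small embedding}

Let $U$ be an open set. A sequence $f=(f_k)$ of embeddings {\it converges on $U$} if each compact subset of $U$ lies in the domain of $f_k$ for large $k$, and the $f_k$ converge uniformly on compact subsets to an injective map $\phi$. By a degree argument the inverses then converge to $\phi^{-1}$ on $\phi(U)$, see for instance \cite[section 2]{cz}. Thus convergent sequences can be composed and inverted term by term. It follows that symplectic homeomorphisms form a pseudogroup and preserve Lebesgue measure, so that a topological symplectic manifold has a volume.

A {\it small sequence} on $U$ is a sequence of exact embeddings converging on $U$ to the inclusion. Nothing is assumed about the functions $S_{f_k}$, which may be unbounded. We will show that a small sequence nevertheless has a well defined action near each point. The action takes values in the vector space $\mathcal R$ of real sequences modulo those tending to $0$. We regard $\R$ as the subspace of convergent sequences.

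Let $g$ be a small sequence on $U$. Let $\iota$ be a convergent sequence of symplectic embeddings, not necessarily exact, whose limit has image in $U$. Then $g^\iota=\iota^{-1}g\iota$ is again a small sequence. Indeed, on any ball we can choose $S_{\iota_k}$, and the composition rule gives
$$S_{g^\iota}=S_g\circ\iota+S_\iota-S_\iota\circ g^\iota$$
on a smaller ball for large $k$. This does not depend on the constant of integration, so the local functions fit together. We have $(gh)^\iota=g^\iota h^\iota$ and $(g^\iota)^\theta=g^{\iota\theta}$.

For a small sequence $g$ on some $D_r\subset T^*Q$ we put
$$A(g)=\big(\ell(O,g_kO)\big)_k\in\mathcal R .$$

\begin{lemma}\label{add}
(i) $A(gh)=A(g)+A(h)$, and $A(\id+s)=s$ for every sequence of constants $s$.

(ii) Let $g$ be small on $D_r$. Let $\theta$ be a sequence of exact embeddings converging on some $D_\rho$ to a map with image in $D_r$. Then $A(g^\theta)=A(g)$.
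\end{lemma}

{\bf Proof} All equations below are in $\mathcal R$. By Theorem \ref{viterbo} we have $\gamma(O,gO)=0$. Hence for any sequence $L$ of Lagrangians lying in a compact subset of $D_r$, parts (ii) and (iii) of Lemma \ref{ell} give
\begin{equation}\label{shift}
\ell(O,gL)=\ell(O,gO)+\ell(gO,gL)=A(g)+\ell(O,L).
\end{equation}
Taking $L=hO$ proves additivity, and $A(\id+s)=s$ is Lemma \ref{ell}(i).

For (ii) take $L=\theta O$, so that $gL=\theta g^\theta O$. Lemma \ref{ell}(iii), applied to $\theta$, gives $\ell(L,gL)=A(g^\theta)$ and $\gamma(L,gL)=\gamma(O,g^\theta O)=0$. Therefore
$$\ell(O,gL)=\ell(O,L)+A(g^\theta),$$
and we compare with (\ref{shift}). \qed

\begin{definition}
A test torus in an open set $U\subset\R^{2m}$ is a sequence $\iota$ of symplectic embeddings which converges on some $D_r\subset T^*T^m$ to a map with image in $U$.
\end{definition}

Every nonempty open set contains a constant test torus, given by a Weinstein neighborhood of a small product of circles. We have to allow nonconstant ones because our charts are only determined up to symplectic homeomorphism.

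\begin{lemma}\label{compact}
Let $g$ be a small sequence on $\R^{2m}$ such that $g_k=\id$ and $S_{g_k}=0$ outside a fixed ball. Then $A(g^\iota)=0$ for every test torus $\iota$.
\end{lemma}

{\bf Proof} Let $\tau_v$ be translation by $v$. If $v$ is small, then $\theta=\iota^{-1}\tau_v\iota$ converges on $D_{r/2}$ to a map into $D_r$ which is close to the inclusion. In terms of the closed forms $\alpha_k=\iota_k^*\lambda-\lambda$ we have
$$\theta_k^*\lambda-\lambda=\iota_k^*(\tau_v^*\lambda-\lambda)+\alpha_k-\theta_k^*\alpha_k .$$
This is exact, because $\theta_k$ is homotopic to the inclusion. So $A(g^{\tau_v\iota})=A(g^\iota)$ by Lemma \ref{add}(ii).

The same argument applies to each translate of $\iota$. Thus $A(g^{\tau_v\iota})$ is a locally constant function of $v\in\R^{2m}$, and it vanishes when $v$ is large. \qed

In the next lemma we identify $T^*T^n\times T^*T^n$ with $T^*T^{2n}$.

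\begin{lemma}\label{swap}
Let $h$ be a small sequence on the ball $B(p,3\rho)\subset\R^{2n}$, and let $\iota,\iota'$ be test tori in $B(p,\rho)$. Then $A(h^\iota\times\id)=A(h^{\iota'}\times\id)$.
\end{lemma}

{\bf Proof} The exchange of factors in $\R^{2n}\times\R^{2n}$ is a unitary map fixing $(p,p)$. It is therefore the time-$1$ map of a Hamiltonian flow preserving the spheres about this point. Cutting off the Hamiltonian, we get a symplectomorphism $\sigma$ which is compactly supported in $B((p,p),3\rho)$ and exchanges the factors on $B((p,p),2\rho)$. We choose $S_\sigma$ with compact support.

Put $\tilde h=h\times\id$. For large $k$ the map $\tilde h_k\sigma^{-1}\tilde h_k^{-1}$ and its primitive are compactly supported in $B((p,p),3\rho)$, so they extend trivially to $\R^{4n}$. The sequence
$$g=(\tilde h\sigma^{-1}\tilde h^{-1})\,\sigma$$
then satisfies the hypotheses of Lemma \ref{compact}. On $B(p,\rho)\times B(p,\rho)$ it equals $(h\times\id)(\id\times h)^{-1}$, as a sequence of exact embeddings. We evaluate it on the test torus $\iota\times\iota'$. Lemmas \ref{compact} and \ref{add}(i) give
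$$A(h^\iota\times\id)=A(\id\times h^{\iota'}).$$
Finally, the exchange of factors in $T^*T^n\times T^*T^n$ is exact, so the right-hand side equals $A(h^{\iota'}\times\id)$ by Lemma \ref{add}(ii). \qed

We denote this common value by $A_p(h)$. It does not depend on $\rho$. Note that any test torus in $B(p,\rho)$ computes $A_q(h)$ for every $q\in B(p,\rho)$.

\begin{lemma}\label{local}
The action $A_p(h)$ depends only on the restriction of $h$ to a neighborhood of $p$, and is locally constant in $p$. It satisfies
$$A_p(hh')=A_p(h)+A_p(h'),\qquad A_p(\id+s)=s,\qquad A_p(h^f)=A_{\phi(p)}(h),$$
where $f$ is any sequence of symplectic embeddings converging near $p$ to $\phi$.
\end{lemma}

{\bf Proof} Only the last formula remains to be checked. If $\iota$ is a test torus close to $p$, then $f\iota$ is a test torus close to $\phi(p)$, and $(h^f)^\iota=h^{f\iota}$. \qed

\section{The symplectic class}

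A {\it lift} of a symplectic homeomorphism $\phi$ between open subsets of $\R^{2n}$ is a sequence of exact embeddings converging to $\phi$. Lifts exist on sufficiently small balls. For two lifts $f,f'$ of $\phi$ we define the locally constant function
$$[f':f]_p=A_p(f^{-1}f').$$
Lemma \ref{local} gives $[f+s:f]=s$ and
\begin{equation}\label{rules}
[f'':f]=[f'':f']+[f':f],\qquad [f'g':fg]_p=[f':f]_{\psi(p)}+[g':g]_p ,
\end{equation}
where $g,g'$ are lifts of $\psi$. For the second formula write $(fg)^{-1}f'g'=(f^{-1}f')^g\,(g^{-1}g')$.

Let $X$ be a topological symplectic manifold. Call an atlas $\{\kappa_a:U_a\to\R^{2n}\}$ {\it admissible} if each transition map $\phi_{ab}=\kappa_a\kappa_b^{-1}$ has a lift $f_{ab}$ on the whole of $\kappa_b(U_a\cap U_b)$.

Any locally finite atlas has an admissible refinement. To see this, choose an open cover by sets $V_a$ with $\overline{V_a}\subset U_a$. For each point $p$ choose a neighborhood $W_p$ which meets only those $\overline{V_a}$ containing $p$. We take $W_p$ so small that the transition maps between charts containing $p$ are defined and have lifts on it. The restrictions of the $\kappa_a$ to the sets $W_p\cap V_a$ then form an admissible atlas.

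Given an admissible atlas and lifts, define
$$\Omega_{abc}(p)=[f_{ab}f_{bc}:f_{ac}]_{\kappa_c(p)},\qquad p\in U_a\cap U_b\cap U_c .$$
These are locally constant functions with values in $\mathcal R$. By (\ref{rules}),
$$\Omega_{abc}+\Omega_{acd}=[f_{ab}f_{bc}f_{cd}:f_{ad}]=\Omega_{bcd}+\Omega_{abd},$$
so they form a \v Cech cocycle. A different choice of lifts $f'_{ab}$ changes it by the coboundary of $[f'_{ab}:f_{ab}]$. The construction is compatible with refinement, and two atlases can be compared by taking an admissible refinement of their union.

\begin{definition}
The symplectic class of $X$ is the class
$$\Omega(X)\in H^2(X;\mathcal R)=\mathrm{Hom}(H_2(X;\Z),\mathcal R)$$
of this cocycle.
\end{definition}

It is natural under isomorphisms and under restriction to open subsets.

\begin{lemma}\label{derham}
(i) If $X$ is given by a smooth symplectic form $\omega$, then $\Omega(X)=[\omega]$.

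(ii) Suppose that $X$ is given by a smooth form $\omega$ on an open set $U$. Let $\eta$ be a closed $2$-form, compactly supported in $U$, such that $\omega+\eta$ is symplectic. Let $X+\eta$ be the structure obtained by replacing $\omega$ with $\omega+\eta$. Then $\Omega(X+\eta)=\Omega(X)+[\eta]$.
\end{lemma}

{\bf Proof} For (i) use Darboux charts and constant lifts. Put $\lambda_a=\kappa_a^*\lambda$ and $S_{ab}=S_{f_{ab}}\circ\kappa_b$. Then
$$d\lambda_a=\omega,\qquad dS_{ab}=\lambda_a-\lambda_b,\qquad \Omega_{abc}=S_{ab}+S_{bc}-S_{ac}.$$
These equations define the de Rham isomorphism, whose sign we fix accordingly.

For (ii) take a cover so fine that each member which meets the support of $\eta$ lies in $U$, together with all members meeting it. For both structures use Darboux charts on the members contained in $U$, and constant lifts between such charts. On members missing the support of $\eta$, use the same charts and lifts for the two structures. We mark the data for $X+\eta$ with primes.

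The differences $\lambda'_a-\lambda_a$ and $S'_{ab}-S_{ab}$ are now defined for all indices, if we read them as zero when the members involved all miss the support. They satisfy the three equations above, with $\eta$ in place of $\omega$ and $\Omega'_{abc}-\Omega_{abc}$ in place of $\Omega_{abc}$. \qed

The property of $\Omega$ which matters for us is its continuity.

\begin{lemma}\label{cont}
(i) For every $X$ the class $\Omega(X)$ is real.

(ii) Let $X,X_1,X_2,\dots$ be structures on the same manifold. Suppose that $X$ has an atlas $\{\kappa_a:U_a\to\R^{2n}\}$ with the following properties. For large $j$ there is a chart $\kappa_a^j$ of $X_j$ on $U_a$, and $\kappa_a^j\to\kappa_a$ uniformly. Each point of $\kappa_b(U_a\cap U_b)$ has a neighborhood, independent of $j$, on which $\phi^j_{ab}=\kappa_a^j(\kappa_b^j)^{-1}$ is a uniform limit of symplectic embeddings for all large $j$. Then $\Omega(X_j)(z)\to\Omega(X)(z)$ for every $z\in H_2(X;\Z)$.
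\end{lemma}

{\bf Proof} We treat both parts together, taking $X_j=X$ for (i). Represent $z$ by a cycle. Refining as above, we can cover the cycle by finitely many sets $U_a$ such that each nonempty $\kappa_b(U_a\cap U_b)$ is relatively compact in a ball $B_{ab}$ with the following property. The maps $\phi_{ab}$ and $\phi_{ab}^j$ of the original atlases are defined on $B_{ab}$ and are uniform limits of symplectic embeddings there, for all large $j$.

Subdivide the cycle finely and assign a member of the cover to each vertex. The value of a \v Cech cocycle on $z$ is then a finite sum $\sum\pm\Omega_{abc}(p)$, over a list of terms $(a,b,c,p)$ which does not depend on the cocycle. For each term choose $\rho$ so that the closed ball of radius $3\rho$ about $\kappa_c(p)$ lies in $\kappa_c(U_a\cap U_b\cap U_c)$. Fix a constant test torus $\iota$ in the concentric ball of radius $\rho$.

Now let $f=(f_{ab})$ be a system of single exact embeddings of the balls $B_{ab}$, uniformly close to the $\phi_{ab}$. We associate to it the real number
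$$F(f)=\sum\pm\,\ell\Big(O,\big((f_{ac}^{-1}f_{ab}f_{bc})^\iota\times\id\big)O\Big).$$
If a sequence of systems $f_k$ converges to $(\phi_{ab})$, then the sequence $F(f_k)$ represents $\Omega(X)(z)$, by definition. Every subsequence of the $f_k$ converges to the same limit. Hence $F(f_{k(i)})-F(f_i)\to0$ for every increasing sequence $k(i)$, and so $F(f_k)$ is a Cauchy sequence. This proves (i).

For large $j$ the same function $F$ computes $\Omega(X_j)(z)$ from systems converging to $(\phi^j_{ab})$. This is because each ball of radius $3\rho$ lies in $\kappa^j_c(U_a\cap U_b\cap U_c)$, while $\kappa_c^j(p)$ lies in the ball of radius $\rho$. We can therefore choose a system $f^j$ within $1/j$ of $(\phi^j_{ab})$ such that
$$|F(f^j)-\Omega(X_j)(z)|<1/j .$$
The systems $f^j$ converge to $(\phi_{ab})$, so $F(f^j)\to\Omega(X)(z)$. This proves (ii). \qed

\section{Inserting twists}

From now on $(M,\omega)$ is as in Theorem \ref{main}. Since $b_1(M)>0$, there are a closed connected cooriented hypersurface $Y$ and an embedded circle $\Gamma$ which meets $Y$ transversally in a single point. The circle is isotropic and its symplectic normal bundle is trivial. So near $\Gamma$ there are coordinates $(x,y,w)\in\R\times\R/\Z\times\R^{2n-2}$ in which
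$$\omega=dx\wedge dy+\omega_0,\qquad \Gamma=\{x=0,\ w=0\},$$
where $\omega_0$ is the standard form in $w$. After a small isotopy of $Y$ we may assume that $Y=\{y=0\}$ near $\Gamma$. For a small $r>0$ put
$$K=\{|x|\le r,\ |w|\le r\},\qquad N=\{|x|<2r,\ |w|<2r\},\qquad M^\circ=M\setminus\overline N .$$
As $\Gamma$ has codimension at least $3$, the map $H_2(M^\circ)\to H_2(M)$ is onto.

We also fix a collar $Y\times[-3,3]$ with coordinate $t$. We arrange that its intersection with $\overline N$ is $(Y\cap\overline N)\times[-3,3]$, that this lies in $\{|y|<1/3\}$, and that $t$ is a positive multiple of $y$ there.

Choose disjoint closed balls $B_1,B_2,\dots$ in $\{|w|<r\}$ which shrink to the origin. Here we use that $n\ge2$. Let $H_i\ge0$ be a smooth function supported in the interior of $B_i$, with
$$\int H_i\,\frac{\omega_0^{n-1}}{(n-1)!}=i .$$
Let $\psi_i^s$ be the flow of the vector field $V_i$ defined by $V_i\rfloor\omega_0=dH_i$. For $\eps\in\{0,1\}^{\mathbb N}$ put $\psi_\eps^s=\prod_i\psi_i^{\eps_is}$. The finite products converge uniformly in $s$, $w$ and $\eps$, because the balls are disjoint and shrink. So $\psi^s_\eps$ is a symplectic homeomorphism which depends continuously on $s$ and $\eps$.

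Let $\chi(x)$ be a smooth nondecreasing function, equal to $0$ for $x\le-r$ and to $1$ for $x\ge r$. Define a homeomorphism of $N$ by
$$u_\eps(x,y,w)=\big(x,y,\psi_\eps^{\chi(x)}(w)\big).$$
Near each point of $N\setminus K$ it equals either the identity or $\id\times\psi^1_\eps$, so it is symplectic there.

\begin{definition}
$X_\eps$ is the topological symplectic structure on $M$ which equals $\omega$ on $M\setminus K$ and equals the pullback of $\omega$ by $u_\eps$ on $N$.
\end{definition}

Restricting to $M^\circ$ and using Lemma \ref{derham}(i), we see that $\Omega(X_\eps)=[\omega]$. On the open set $N_i=\{|x|<2r,\ w\in\mathrm{int}\,B_i\}$ the map $u_\eps$ is smooth. Since $\psi_i^s$ preserves $H_i$, the structure there is given by the form
\begin{equation}\label{form}
u_\eps^*\omega=\omega+\eps_i\,d\chi\wedge dH_i .
\end{equation}

We say that $\eps'$ is obtained from $\eps$ by {\it adding the $i$th twist} if $\eps_i=0$, $\eps'_i=1$, and the other digits agree. The two structures then coincide outside the compact set $K_i=\{|x|\le r,\ w\in\mathrm{supp}\,H_i\}$. We first observe that the twist can be switched on as we travel along $\Gamma$, and that doing so adds volume.

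\begin{lemma}\label{hybrid}
Let $\eps'$ be obtained from $\eps$ by adding the $i$th twist. Then there is a topological symplectic structure $Z$ on $M\setminus Y$ which equals $X_\eps$ on $Y\times(0,3)$, equals $X_{\eps'}$ on $Y\times(-3,0)$, and equals $\omega$ outside $K$. The complement of the collar has volume at least $i$ with respect to $Z$.
\end{lemma}

{\bf Proof} On $N\setminus Y$ we regard $y$ as lying in $(0,1)$. Let $\beta(y)$ be smooth and nondecreasing, equal to $0$ for $y\le1/3$ and to $1$ for $y\ge2/3$. On $N_i\setminus Y$ consider the closed form
$$\omega'=\omega+d\chi\wedge d(\beta H_i).$$
We compute
$$(\omega')^n=\big(1+\chi'(x)\beta'(y)H_i(w)\big)\,\omega^n ,$$
so $\omega'$ is symplectic. It agrees with $\omega$ outside $K_i$. We can therefore define $Z$ to be $\omega'$ on $N_i\setminus Y$ and $X_\eps$ outside $K_i$.

By (\ref{form}), $Z$ is as required on the two sides of the collar. The part of $N_i$ where $1/3<y<2/3$ is disjoint from the collar. Its volume is at least $\int\chi'\beta'H_i\,\omega^n/n!=i$. \qed

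The next lemma gives a second way of passing between $X_\eps$ and $X_{\eps'}$, provided that alternative (a) fails. We use the theorem of Lusin and Sierpi\'nski that a continuous image of a Polish space in another Polish space has the Baire property \cite[Theorem 21.6]{ke}. In particular, if such an image is not meagre, then it is comeagre in some nonempty open set.

\begin{lemma}\label{baire}
Suppose that for some $X=X_{\eps_0}$ the set of $\eps$ with $X_\eps\cong X$ is not meagre. Then there are sequences $\eps(j)$ and $\eps'(j)$, the second obtained from the first by adding the $i_j$th twist for some $i_j\ge j$, and isomorphisms $G_j:X_{\eps(j)}\to X_{\eps'(j)}$, such that

(i) $G_j\to\id$ uniformly on $M$;

(ii) each point of $M^\circ$ has a neighborhood, independent of $j$, on which $G_j$ is a uniform limit of $\omega$-symplectic embeddings for all large $j$.
\end{lemma}

{\bf Proof} Write $U^1=M\setminus K$, $U^2=N$, $u^1_\eps=\id$ and $u^2_\eps=u_\eps$. Thus $u^b_\eps$ is an isomorphism from $(U^b,X_\eps)$ to $(U^b,\omega)$ for $b=1,2$. Fix a finite atlas for $X$ and a countable base for the topology of $M$.

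Consider finite collections $\mathcal V$ of triples $(V,\kappa,b)$. Here $V$ belongs to the base, $\kappa$ is a chart of the atlas whose domain contains $\overline V$, and $b\in\{1,2\}$. We require the sets $V$ to cover $M$. There are countably many such collections. Let
$$P_{\mathcal V}\subset\{0,1\}^{\mathbb N}\times\mathrm{Homeo}(M)$$
consist of the pairs $(\eps,\Phi)$ which satisfy two conditions for every triple in $\mathcal V$. The first is that $\Phi(\overline V)\subset U^b$. The second is that
$$u^b_\eps\,\Phi\,\kappa^{-1}:\kappa(V)\to(M,\omega)$$
is a uniform limit of symplectic embeddings.

With the uniform topology, $\mathrm{Homeo}(M)$ is a Polish group. The first condition is open, and the second is closed within the set where the first holds. Hence $P_{\mathcal V}$ is a Polish space. By compactness of $M$, a homeomorphism $\Phi$ is an isomorphism $X\to X_\eps$ exactly when $(\eps,\Phi)\in P_{\mathcal V}$ for some $\mathcal V$.

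By hypothesis, then, some $P=P_{\mathcal V}$ has non-meagre projection to $\{0,1\}^{\mathbb N}$. There is a point $(\eps_\infty,\Phi)\in P$ all of whose neighborhoods in $P$ have non-meagre projection. Otherwise $P$ would be covered by countably many open sets with meagre projection.

Let $C_j$ be the projection of the open $1/j$-ball about this point. It is comeagre in some cylinder set, obtained by prescribing the first $m$ digits. Choose $i_j>\max(j,m)$. Reversing the $i_j$th digit is a homeomorphism of the cylinder set, so $C_j$ meets its image under this reversal. We obtain points $(\eps(j),\Phi_j)$ and $(\eps'(j),\Phi'_j)$ of the ball, where $\eps'(j)$ is obtained from $\eps(j)$ by adding the $i_j$th twist.

Put $G_j=\Phi'_j\Phi_j^{-1}$. Since $\Phi_j$ and $\Phi'_j$ both converge to $\Phi$, we have (i).

For (ii), let $p\in M^\circ$ and choose a triple with $\Phi^{-1}(p)\in V$. As $p\notin N$, this triple has $b=1$. Thus $\Phi_j\kappa^{-1}$ and $\Phi'_j\kappa^{-1}$ are uniform limits of symplectic embeddings on the fixed set $\kappa(V)$. A closed ball about $p$ in $\Phi(V)$ lies in $\Phi_j(V)$ for all large $j$. On this ball
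$$G_j=(\Phi'_j\kappa^{-1})(\Phi_j\kappa^{-1})^{-1}$$
is a uniform limit of symplectic embeddings. \qed

\section{Conclusion of proof}

We begin with Theorem \ref{alt}. Suppose that (a) fails. Take $\eps(j)$, $\eps'(j)$ and $G_j$ from Lemma \ref{baire}, and let $Z_j$ be the corresponding structures on $M\setminus Y$ from Lemma \ref{hybrid}. We will close up $Z_j$ across $Y$ by means of $G_j$.

We use the theorem of R. Edwards and R. Kirby \cite[Theorem 5.1]{ek}, which holds in all dimensions. Let $C$ be a compact subset of an open set $U\subset M$. The theorem says that an embedding $U\to M$ which is close enough to the inclusion can be altered on a compact subset of $U$ so that it becomes the identity on $C$. Moreover, the new embedding tends to the inclusion when the old one does.

Apply this to $G_j$, with $C=Y\times[-\frac12,\frac12]$ and $U=Y\times(-\frac34,\frac34)$. For large $j$ we get homeomorphisms $G'_j$ of $M$ which tend to the identity, fix $C$ pointwise, and equal $G_j$ outside $U$. Then $E_j=G_j(G'_j)^{-1}$ tends to the identity, is supported in $Y\times(-1,1)$, and equals $G_j$ on $C$.

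Define a structure $X'_j$ on $M$ by
$$X'_j=\left\{\begin{array}{ll} Z_j & \mbox{on } M\setminus(Y\times[-1,0]),\\[2pt] E_j^*X_{\eps'(j)} & \mbox{on } Y\times(-2,\tfrac12).\end{array}\right.$$
The two definitions agree on the overlap. On $Y\times(-2,-1)$ we have $E_j=\id$, and both give $X_{\eps'(j)}$. On $Y\times(0,\frac12)$ we have $E_j=G_j$, and both give $X_{\eps(j)}$. By Lemma \ref{hybrid}, the volume of $X'_j$ is at least $j$.

We claim that $\Omega(X'_j)\to[\omega]$. It is enough to check this on $M^\circ$, where we apply Lemma \ref{cont} with limiting structure $\omega$. At points of $M^\circ$ outside $Y\times[-1,0]$ we use Darboux charts of $\omega$ which avoid this set and do not depend on $j$. At the remaining points we use charts $\kappa\circ E_j$, where $\kappa$ is a Darboux chart in $M^\circ\cap(Y\times(-2,\frac12))$. We restrict these to relatively compact parts of the domain of $\kappa$, and they converge uniformly to $\kappa$.

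The transition maps between two charts of the same kind are smooth, symplectic and independent of $j$. Between charts of different kinds they are locally the identity or $G_j^{\pm1}$, written in Darboux coordinates. So Lemma \ref{baire}(ii) supplies the remaining hypothesis of Lemma \ref{cont}, and the claim follows.

It remains to remove the small error $e_j=\Omega(X'_j)-[\omega]$. Any class in $H_2(M\setminus Y)$ is represented by a cycle in $M^\circ\setminus(Y\times[-1,0])$, and on this set $X'_j=\omega$. So $e_j$ lies in the kernel of $H^2(M;\R)\to H^2(M\setminus Y;\R)$.

By the Thom isomorphism this kernel consists of the classes of forms $\zeta(t)\,dt\wedge\nu$, where $\zeta$ is a fixed bump function supported in $(1,2)$ and $\nu$ is a closed $1$-form on $Y$. Changing $\nu$ by an exact form, we may assume that it vanishes near the disk $Y\cap\overline N$. These forms are then supported in the region where $X'_j=\omega$. Choose such a representative $\eta(e)$ depending linearly on the class $e$.

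Since $e_j\to0$, the form $\omega-\eta(e_j)$ is symplectic for large $j$. By Lemma \ref{derham}(ii) the structure $X'_j-\eta(e_j)$ has class exactly $[\omega]$. It is unchanged outside the collar, so its volume is still at least $j$. Thus (b) holds, and Theorem \ref{alt} is proved.

\medskip

We can now deduce Theorem \ref{main}. Let $X$ be a structure on $M$ of class $[\omega]$, and suppose that $\Phi:(M_1,\omega_1)\to X$ is an isomorphism from a smooth symplectic manifold. By the naturality of $\Omega$ and Lemma \ref{derham}(i),
\begin{equation}\label{class}
[\omega_1]=\Phi^*[\omega].
\end{equation}

Suppose first that (b) holds. Since $\Phi$ preserves volume, (\ref{class}) shows that every smoothable structure of class $[\omega]$ has volume $\int_M\omega^n/n!$. The structures in (b) with larger volume are therefore not smoothable, and those with different volumes are not isomorphic.

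Suppose instead that (a) holds. There are countably many closed smooth manifolds $M_1$ up to diffeomorphism, and countably many homotopy classes of maps $M_1\to M$. So (\ref{class}) leaves countably many possibilities for the pair $(M_1,[\omega_1])$. The symplectic forms in a fixed class are an open subset of a separable affine Fr\'echet space, and so have countably many path components. By Moser's theorem, forms in the same component are symplectomorphic.

Hence the smoothable $X_\eps$ fall into countably many isomorphism classes. By (a) the corresponding set of $\eps$ is meagre. Its complement is not meagre, by Baire's theorem, and so by (a) again it meets uncountably many isomorphism classes. These are non-smoothable structures of class $[\omega]$, and the proof of Theorem \ref{main} is complete. \qed

\end{document}
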